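\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Bd}{Bd}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\C}{\mathcal C}

\title{\normalsize\bf BRANCHED COVERINGS OVER A GIVEN KNOT\\ AND THE UNDECIDABILITY OF 2-UNIVERSALITY}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We consider branched coverings of $S^3$ with local degrees at most two. For each closed orientable 3-manifold $M\ne S^3$, we prove that no algorithm decides whether $M$ is such a covering over a given knot. No algorithm decides whether a knot is 2-universal, that is, whether every closed orientable 3-manifold is such a covering over it. Moreover, there is a single knot for which the set of covering manifolds is not recursive.

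\medskip\noindent{\sl Keywords}\/: branched covering, 3-manifold, universal knot, tangle, undecidability, domino problem.

\medskip\noindent{\sl AMS Classification}\/: 57M12, 57K10, 03D35.
\end{abstract}

\section*{Introduction and main results}

Every closed orientable 3-manifold is a simple branched covering of $S^3$, by Hilden \cite{H74} and Montesinos \cite{M74}. Representation theorems of this kind depend on the freedom to choose the branching set. For instance, Zuddas \cite{Z07} realizes any homologically non-trivial Dehn twist of a bounded surface as the lifting of a half-twist by adding branching points, and he asks what can be realized when none is added. We study the problem with a fixed branching set in dimension three: {\sl given a knot $K$, which manifolds are coverings of $S^3$ branched over $K$?}

The answer can be ``all of them''. Thurston \cite{T82} found a link with this property and called it {\sl universal}, and Hilden, Lozano and Montesinos \cite{HLM85} proved that the figure-eight knot is universal. A knot has only finitely many simple coverings, so these are too few for universality, but their local model is enough. Let us call a branched covering {\sl locally simple} if its local degrees are at most two. A knot is {\sl 2-universal} if every closed, connected, orientable 3-manifold is a locally simple covering of $S^3$ branched over it. Such knots exist \cite{HLM04}; see also \cite{B07} for explicit 2-universal links.

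Our aim is to show that they cannot be recognized. We do so by a reduction from the periodic domino problem, which is undecidable by Gurevich and Koryakov \cite{GK72}.

\begin{theorem}\label{main}
Let $M\ne S^3$ be a closed, connected, orientable 3-manifold. There is an algorithm which assigns to each tile set $\W$ a knot $K\subset S^3$ such that:
\begin{enumerate}
\item[(i)] if $\W$ tiles the plane periodically, then $K$ is 2-universal;
\item[(ii)] otherwise, $M$ is not a locally simple covering of $S^3$ branched over $K$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{undec}
No algorithm decides from a knot diagram whether the knot is 2-universal. For each fixed $M$ as above, no algorithm decides whether $M$ is a locally simple covering of $S^3$ branched over the knot.
\end{corollary}

\begin{corollary}\label{degree}
Fix $M$ as above. Among the knots over which $M$ is a locally simple covering, the least degree of such a covering is not bounded by any computable function of the crossing number.
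\end{corollary}

The problem remains undecidable if we fix the knot and let the manifold vary. We denote by $\Sigma(a_1,a_2,a_3)$ the Seifert homology sphere with three exceptional fibers of the indicated multiplicities.

\begin{theorem}\label{single}
There is a knot $K$ for which no algorithm decides, given $n$, whether the connected sum of $\Sigma(2,7,11)$ with $n$ copies of $\Sigma(2,7,13)$ is a locally simple covering of $S^3$ branched over $K$.
\end{theorem}

These results contrast with the solvability of the homeomorphism problem for closed orientable 3-manifolds \cite{K19}, and of the classical decision problems for their groups \cite{AFW15}. Questions about finite quotients of arbitrary finitely presented groups are known to be undecidable, by Slobodskoi \cite{S81} and by Bridson and Wilton \cite{BW15}. Those results do not apply here, because the relations of a knot group cannot be prescribed.

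Instead, we make the topology of the covering manifold impose conditions on the monodromy. The main construction is a tangle with two unknotted strings. Its double covering over either string is a ball, while no connected locally simple covering that branches over both strings can be embedded in $M$. Inserting this tangle in a link forces two chosen meridians to act with disjoint supports. Finitely many conditions of this kind express a tiling problem. They also force a covering to factor through a given one, which allows us to pass from links to knots. The bound on the local degrees is used in an essential way, and we do not settle the corresponding questions for arbitrary local degrees.

Section \ref{prelim} contains notation and standard facts, and Section \ref{cor} the proofs of the corollaries. The tangle is constructed in Section \ref{tangles}, and the passage from links to knots is in Section \ref{knots}. The two theorems are proved in Sections \ref{proof1} and \ref{proof2}. We end with some remarks and questions.

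\section{Preliminaries}\label{prelim}

We work in the PL category. All 3-manifolds are compact and orientable, closed ones are connected, and homeomorphisms need not preserve orientations. Homology spheres are integral. We write $\Bd X$ for the boundary of $X$, and $\Sigma_d$ for the symmetric group.

\paragraph{Branched coverings.}
Let $L$ be a link in $N=S^3$, or a tangle in $N=B^3$. A {\sl covering over $L$} is a finite branched covering of $N$ whose branching set is contained in $L$. Such coverings correspond to actions of $G=\pi_1(N-L)$ on finite sets $\Omega$ of {\sl sheets}, and the connected ones correspond to transitive actions. All actions are on the left. A {\sl meridian} is a small loop around $L$, joined to the base point by a path called its {\sl tail}. The local degrees are the lengths of the cycles of the meridians. So a covering is locally simple if and only if the squares of the meridians act trivially. It is {\sl simple} if the meridians act as transpositions. A component of the preimage of $L$ is {\sl singular} if its local degree exceeds one, and {\sl pseudo-singular} otherwise.

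Given an action, $\supp g$ is the set of sheets moved by $g\in G$. We put $v^g=gvg^{-1}$, so that $\supp v^g=g\supp v$, and we write $u\perp v$ if $u$ and $v$ have disjoint supports. A sheet in $\supp v$ which is fixed by $g$ belongs to $\supp v^g$. This gives the implication
\begin{equation}\label{force}
u\perp v^g\quad\Longrightarrow\quad \supp u\cap\supp v\subset\supp g,
\end{equation}
which we use repeatedly.

\paragraph{Split links.}
The group of a split union of links $L_i$ is the free product of their groups $G_i$. Given a transitive action on $\Omega$, form the bipartite graph which joins each $G_i$-orbit to the sheets it contains. Lifting the splitting spheres shows that the covering manifold is the connected sum of the coverings over the $L_i$ given by all these orbits, and of one $S^1\times S^2$ for each independent cycle of the graph.

\paragraph{Torus knots.}
The torus knot $K(r,s)$ is a regular fiber of a Seifert fibration of $S^3$ with exceptional fibers of multiplicities $r$ and $s$. This fibration lifts to any connected covering $Z\to S^3$ over $K(r,s)$. The covering has degree $mf$, where $f$ is its degree on a generic fiber and $m$ is the degree of the induced branched covering of orbit surfaces.

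Suppose that a fiber of multiplicity $\alpha$ is mapped with degree $\ell$ onto a fiber of multiplicity $\alpha_0$. Let $e$ be the local degree along it, and let $j$ be the local degree of the orbit map at the corresponding point. Looking at the nearby fibers we get $\alpha\ell=\alpha_0f$, and the degree on a fibered neighborhood is $\ell e=jf$. Hence
\begin{equation}\label{mult}
\alpha\ell=\alpha_0f,\qquad \alpha j=\alpha_0e.
\end{equation}
If $Z$ is a homology sphere, then its orbit surface is a sphere, its multiplicities are pairwise coprime, and their product $\Pi$ is, up to sign, the linking number of two regular fibers \cite{EN85}. Computing in two ways the linking number of the preimages of two generic fibers, we obtain $m^2\Pi=mf\cdot rs$, that is,
\begin{equation}\label{link}
m\,\Pi=rsf.
\end{equation}

\paragraph{A complexity for closed 3-manifolds.}
Let $\sigma(M)$ be the number of prime summands of $M$ which either are not homology spheres, or have the form $\Sigma(3,5,e)$ with $e>1$. This number is additive under connected sum. We put
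$$\kappa(M)=\sigma(M)+\dim H_1(M;\Z_7).$$

\paragraph{Tilings.}
A {\sl tile set} is a finite set $\W=\{1,\dots,N\}$ with two relations, which say when a tile may be placed immediately to the right of another, and immediately above another. Let $X$ be a set with two commuting permutations $a$ and $b$. A {\sl tiling} of $X$ is a map $\theta:X\to\W$ such that, for all $s\in X$, the tile $\theta(as)$ may be placed to the right of $\theta(s)$ and $\theta(bs)$ may be placed above it. On $\Z^2$, and on a {\sl torus} $\Z_{n_1}\times\Z_{n_2}$, we take the unit translations as $a$ and $b$.

The set $\W$ {\sl tiles the plane periodically} if it tiles some torus. This happens as soon as it tiles some non-empty finite $X$, as one sees from the map $(i,j)\mapsto\theta(a^ib^js)$. No algorithm decides whether a tile set tiles the plane periodically \cite{GK72}.

\section{Proofs of corollaries}\label{cor}

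Here we assume Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{undec}]
For the knot given by the theorem, each of the two properties holds if and only if $\W$ tiles the plane periodically.
\end{proof}

\begin{proof}[Proof of Corollary \ref{degree}]
Suppose that there is a computable bound, which we may take to be increasing. From a knot diagram we can list the locally simple monodromies up to that degree, triangulate the covering manifolds, and compare them with $M$ by \cite{K19}. This contradicts Corollary \ref{undec}.
\end{proof}

\section{Constraints and tangles}\label{tangles}

\begin{definition}
A system of constraints on a link $L_0$ is a finite set $\C$ of pairs of meridians. A covering over $L_0$ is admissible for $\C$ if it is connected and locally simple, and $u\perp v$ for all $(u,v)\in\C$.
\end{definition}

The goal of this section is to replace the constraints by knotting.

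\begin{proposition}\label{realize}
Given $(L_0,\C)$ and an integer $k\geq0$, one can construct a link $L$, with as many components as $L_0$, such that:
\begin{enumerate}
\item[(i)] if $M$ is an admissible covering over $L_0$, then it is a locally simple covering over $L$ of the same degree;
\item[(ii)] if $M$ is a locally simple covering over $L$ and $\kappa(M)\leq k$, then it is an admissible covering over $L_0$ of the same degree.
\end{enumerate}
\end{proposition}

Throughout the section $n=k+2$. We use two pieces that impose opposite conditions on the cycles of a permutation. The first is a knot $J$, which forces some length to be divisible by $7$ unless the permutation is trivial. The second is a pretzel tangle, which forces all lengths to be prime to $7$.

\paragraph{The knot $J$.}
In the next two lemmas the local degrees are arbitrary.

\begin{lemma}\label{onecycle}
Let $Z$ be a homology sphere which is a covering over $K(3,5)$. Suppose that a meridian has exactly one non-trivial cycle, of length $e$. Then either $Z=\Sigma(3,5,e)$ or $7$ divides $e$.
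\end{lemma}

\begin{proof}
There is a single singular component, and it has $\ell=1$. By (\ref{mult}) its multiplicity is $f$, and $e=jf$. The other fibers over the knot have $\alpha=j=1$. So $f$ divides $\Pi$, and (\ref{link}) shows that $m$ divides $15$.

A fiber over the exceptional fiber of multiplicity $3$ has $(\alpha,j)=(1,3)$ or $(3,1)$. The second type occurs at most once, since the multiplicities are coprime. Hence $m\equiv0$ or $1\pmod 3$, and likewise $m\equiv 0$ or $1\pmod 5$. It follows that $m=1$ or $m=15$.

If $m=1$, then $e=f$ and the multiplicities are $3$, $5$ and $e$. If $m=15$, the Riemann--Hurwitz formula for the orbit map reads $28=5\cdot2+3\cdot4+(j-1)$. So $j=7$ and $e=7f$.
\end{proof}

Let $J$ be the connected sum of $2n$ copies of $K(3,5)$.

\begin{lemma}\label{sum}
Let $Z$ be a connected covering over $J$ of degree greater than one. If no local degree is divisible by $7$, then $\sigma(Z)\geq n$.
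\end{lemma}

\begin{proof}
View $J$ as an unknot which has been knotted inside $2n$ disjoint balls. The preimage of the complement of these balls consists of one punctured 3-sphere for each cycle of a meridian, and each of them has $2n$ boundary spheres. A component of the preimage of a ball is a punctured copy of a covering $Z_v$ over $K(3,5)$, with one boundary sphere for each cycle of its meridian. Let $\Delta$ be the graph dual to this decomposition. Then $Z$ is the connected sum of the $Z_v$ and of $b_1(\Delta)$ copies of $S^1\times S^2$.

There are $\nu\geq1$ non-trivial cycles. Let $\Delta'\subset\Delta$ be the union of the $2n\nu$ edges at the corresponding vertices. Suppose that $\lambda$ of the vertices $Z_v$ have valence one in $\Delta'$. Each of these has $\sigma(Z_v)\geq1$ by Lemma \ref{onecycle}. At most $n\nu-\lambda/2$ other vertices $Z_v$ belong to $\Delta'$, so
$$b_1(\Delta)\geq b_1(\Delta')\geq 1+2n\nu-\nu-\lambda-(n\nu-\lambda/2)\geq n-\lambda/2 .$$
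Therefore $\sigma(Z)\geq\lambda+b_1(\Delta)\geq n$.
\end{proof}

\paragraph{The pretzel tangle.}
Place side by side $2n+2$ vertical two-string braids, with
$$(h_1,\dots,h_{2n+2})=(7,-7,\dots,7,-7,1,1)$$
half-twists. Join the upper right end of each braid to the upper left end of the next, and do the same for the lower ends. This gives a tangle $P$ in a ball $B'$. Since there is an even number of braids and every $h_i$ is odd, one string of $P$ joins the two upper ends and the other joins the two lower ends. Neither string crosses itself, so each is unknotted. The {\sl equator} is the horizontal circle of $\Bd B'$ which separates the upper ends from the lower ones.

Let $\Gamma$ be the quotient of $\pi_1(B'-P)$ by the squares of the meridians. Let $x_0,\dots,x_{2n+2}$ be the Wirtinger generators of the upper arcs, from left to right, and let $y_0,\dots,y_{2n+2}$ be those of the lower arcs. A half-twist turns a pair of involutions $(x,x')$ into $(xx'x,x)$, so it multiplies both on the left by $xx'$. Hence
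$$\Gamma=\langle\, c,x_0,\dots,x_{2n+2}\mid x_i^2=1,\ (x_{i-1}x_i)^{h_i}=c\,\rangle,\qquad y_i=cx_i .$$
Each $x_i$ conjugates $c$ to $c^{-1}$. The equator represents $x_0x_{2n+2}$, up to conjugation and inversion.

\begin{lemma}\label{pretzel}
Let $X\to B'$ be a connected locally simple covering over $P$, of degree $d$. Suppose that $X$ embeds in a closed 3-manifold $M$ with $\kappa(M)\leq k$. Then $c$ acts as a $d$-cycle, $7$ does not divide $d$, the element $x_0x_{2n+2}$ acts as $c^2$, and $\Bd X$ is a sphere.
\end{lemma}

\begin{proof}
The subgroup $\langle c\rangle$ is normal, and
$$\bar\Gamma=\Gamma/\langle c\rangle=\langle\, x_0,\dots,x_{2n}\mid x_i^2=(x_{i-1}x_i)^7=1\,\rangle$$
is the reflection group of a hyperbolic polygon with $2n$ angles $\pi/7$ and one ideal vertex. The meridians are sent to reflections. The group of $\Bd B'-P$ is sent to $\langle x_0,x_{2n}\rangle$, the stabilizer of the ideal vertex.

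Let $m$ be the number of cycles of $c$, and suppose that $m>1$. The group $\bar\Gamma$ acts transitively on these cycles. Let $H\subset\Gamma$ be the stabilizer of a sheet. Its image $\bar H\subset\bar\Gamma$ has index $m$. Adding a point at each cusp of $\mathbb H^2/\bar H$, we get a compact connected surface $S$, possibly with boundary, made of $m$ polygons. Let $\beta$ be the number of its interior cone points, all of order $7$, and let $S^\circ$ be their complement.

Forgetting the mirrors and filling the cusps gives a surjection $\bar H\to H_1(S^\circ;\Z_7)$ which kills the reflections and the cusp stabilizers. Now $\pi_1(X)$ is the quotient of $H$ by the meridians it contains. So we get a surjection $H_1(X;\Z_7)\to H_1(S^\circ;\Z_7)$ which kills the image of $H_1(\Bd X;\Z_7)$. A class in $H^1(X;\Z_7)$ that vanishes on $\Bd X$ extends to $M$. Therefore
\begin{equation}\label{lower}
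k\geq\dim H_1(M;\Z_7)\geq\dim H_1(S^\circ;\Z_7)\geq1-\chi(S)+\beta .
\end{equation}

We estimate $\chi(S)$ from the action on the $m$ cycles. The $x_i$ are conjugate in $\bar\Gamma$, so they all consist of the same number $\tau\geq1$ of transpositions. For $1\leq i\leq 2n$, the orbits of the dihedral group $\langle x_{i-1},x_i\rangle$ have size $1$, $2$, $7$ or $14$. Let $\beta_i$, $\gamma_i$, $\delta_i$ be the numbers of orbits of size $2$, $7$, $14$. Then
$$\tau=\beta_i+3\gamma_i+7\delta_i,\qquad \beta=\textstyle\sum\beta_i .$$
Each of the $2n+1$ sides of the polygon gives $m-\tau$ edges of $S$. The $i$-th finite vertex gives $m-\tau-3\gamma_i-6\delta_i$ vertices, and the ideal one gives at most $m-\tau$. So $\chi(S)\leq m-\sum(3\gamma_i+6\delta_i)$.

Exactly $\gamma_i$ points are moved by $x_i$ and fixed by $x_{i-1}$. Since every point is moved by some generator, $m\leq2\tau+\sum\gamma_i$. Thus
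$$\chi(S)\leq2\tau-\sum(2\gamma_i+6\delta_i)\leq2\tau-\frac12\sum(\tau-\beta_i)=(2-n)\tau+\frac\beta2\leq-k+\frac\beta2 .$$
This contradicts (\ref{lower}). Hence $m=1$, and $c$ is a $d$-cycle.

The product $x_{i-1}x_i$ commutes with $c$, so it acts as a power $c^{j_i}$, where $h_ij_i\equiv1\pmod d$. It follows that $7$ does not divide $d$ and that $\sum j_i\equiv 2\pmod d$. So $x_0x_{2n+2}$ acts as $c^2$.

Finally, identify the sheets with $\Z_d$ so that $c(t)=t+1$. Then $x_i$ and $y_i$ have the form $t\mapsto t_i-t$ and $t\mapsto t_i+1-t$. Together they have two fixed points, and hence $d-1$ transpositions. So $\Bd X$ is a connected surface with Euler characteristic $2d-2(d-1)=2$.
\end{proof}

\paragraph{The tangle $T$.}
Enlarge $B'$ by a collar, and extend the four ends of $P$ radially. Let $\eta$ be the copy of the equator in the middle sphere of the collar. Replace a tubular neighborhood of $\eta$ by the exterior $E$ of $J$, gluing the meridian of $J$ to the preferred longitude of $\eta$, and the longitude of $J$ to the meridian of $\eta$. We call the resulting pair $(B,T)$.

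The curve $\eta$ bounds two hemispheres, each of which misses one of the strings. The replacement takes place in a ball neighborhood of either hemisphere, and turns it into $E$ with a 2-handle attached along a meridian, which is again a ball. Hence $B$ is a ball, and each string of $T$ is unknotted. Informally, $T$ is obtained by tying the two upper ends of $P$, in parallel, into the knot $J$.

\begin{lemma}\label{rigid}
Let $X\to B$ be a connected locally simple covering over $T$. If $X$ embeds in a closed 3-manifold $M$ with $\kappa(M)\leq k$, then the covering either has degree one, or is the double covering branched over one string.
\end{lemma}

\begin{proof}
Lemma \ref{pretzel} applies to each component of the preimage of $B'$. A meridian of $J$ on $\Bd E$ is joined to the equator by a radial annulus which misses $T$. So its cycles have the same lengths as those of $c^2$, and none of these is divisible by $7$. Moreover, the lifts of the equator are disjoint curves on spheres, so they bound disjoint discs in the preimage of $B'$. Adding the lifts of the annulus, we see that the lifts of the meridian of $J$ bound disjoint discs outside the preimage of $E$.

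Let $\widetilde E$ be a component of the preimage of $E$, and let $Z$ be the covering over $J$ which it determines. Attach to each boundary torus of $\widetilde E$ a neighborhood of one of those discs. The result is a punctured copy of $Z$ inside $M$. So $Z$ is a connected summand of $M$, and $\sigma(Z)\leq k<n$. By Lemma \ref{sum}, $\widetilde E\to E$ has degree one.

Thus $\pi_1(E)$ acts trivially on all sheets. In particular $c^2$ acts trivially. The quotient of $\pi_1(B-T)$ by the normal closure of $\pi_1(E)$ is generated by $\pi_1(B'-P)$, so the latter group acts transitively. Then $c$ is a single cycle, and the degree is at most two. If it is two, then $c=y_0x_0$ shows that exactly one of $x_0$, $y_0$ acts non-trivially. These are meridians of the two strings.
\end{proof}

\begin{proof}[Proof of Proposition \ref{realize}]
For each $(u,v)\in\C$, the two tails form a path with both ends on $L_0$. After a small perturbation, these paths are disjoint embedded arcs. A regular neighborhood of such an arc is a ball which meets $L_0$ in a trivial two-string tangle. The two generators of the group of this tangle are sent to $u^{\pm1}$ and $v^{\pm1}$, up to simultaneous conjugation. So, for a locally simple covering, $u\perp v$ holds if and only if each component of the preimage of the ball has degree one or is the double covering over one string.

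To get $L$, replace each of these tangles by $(B,T)$, respecting the pairing of the end points. In both tangles each string is unknotted. So the connected coverings of the kinds just described are balls in both cases, and they restrict to the same coverings of the boundary sphere. Exchanging them changes neither the covering manifold nor the degree. This proves (i). By Lemma \ref{rigid}, a covering as in (ii) has only components of these kinds over the copies of $B$, so the exchange can be reversed.
\end{proof}

\section{From links to knots}\label{knots}

\begin{proposition}\label{transfer}
Given a link with constraints $(L_0,\C)$, one can construct a knot with constraints $(K_0,\C')$ such that the same closed 3-manifolds are admissible coverings over $L_0$ and over $K_0$.
\end{proposition}

Let $r$ be the number of components of $L_0$, and put $d=6r+7$. We consider a simple $d$-fold covering $p:S^3\to S^3$ over a knot $K_0$, together with a link $\Lambda$ made of $r$ pseudo-singular components, each mapped homeomorphically onto $K_0$. Let $G$ be the group of $K_0$. The monodromy $\omega:G\to\Sigma_d$ is onto, since its image is transitive and generated by transpositions. The stabilizer of sheet $1$ is $H=\pi_1(S^3-p^{-1}(K_0))$.

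In this section each meridian comes with a specified tail, and conjugation acts on tails. For a meridian $u$, let $A(u)$ be the set of sheets from which its tail lifts to a path ending on $\Lambda$ or on the singular component. It consists of the two sheets moved by $\omega(u)$ and of $r$ more sheets, and
$$A(u^g)=\omega(g)A(u).$$
As $\omega$ is onto, these two sheets and the other $r$ can be prescribed at will.

Let $H_0\subset H$ be generated by the meridians $w$ with $1\notin A(w)$. These lift to meridians of pseudo-singular components outside $\Lambda$, so $H_0$ maps trivially to $\pi_1(S^3-\Lambda)$. On the other hand, $\omega(H_0)$ contains every transposition which fixes $1$. It follows that
\begin{equation}\label{separate}
\text{if } 1\in A(u)\cap A(v),\text{ then } A(u)\cap A(v^h)=\{1\}\text{ for some }h\in H_0 .
\end{equation}

The idea of placing a link in the pseudo-singular set of a covering over a knot is due to Hilden, Lozano and Montesinos \cite{HLM04}. We need a version with many spare sheets.

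\begin{lemma}\label{embed}
One can choose $K_0$, $p$ and $\Lambda$ so that $\Lambda$ is equivalent to $L_0$.
\end{lemma}

\begin{proof}
Start with an unknot labelled $(1\ 2)$. For $j=3,\dots,d$, tie in it a small trefoil, non-trivially coloured by $(1\ 2)$, $(1\ j)$, $(2\ j)$. The simple 3-fold covering over the trefoil is $S^3$. Decomposing as in the proof of Lemma \ref{sum}, we find that all the pieces are punctured spheres and that the dual graph is a tree. So the covering manifold is $S^3$. The longitude of each trefoil commutes with $(1\ 2)$ and involves only the sheets $1,2,j$, so it fixes $3,\dots,d$. Hence there are $d-2$ pseudo-singular components, each of degree one. Let $\Lambda$ consist of $r$ of them.

It is enough to realize an arbitrary crossing change of $\Lambda$. Such a change takes place in a neighborhood of an arc $\gamma$ with both ends on $\Lambda$, and we may isotope $\gamma$ in the complement of $\Lambda$. Let it pass through the base point in sheet $1$, and meet $p^{-1}(K_0)$ only at its ends. Its two halves project to the tails of two meridians $u$ and $v$. Finger moves of $\gamma$ across the other pseudo-singular components replace $v$ by $v^h$, for any $h\in H_0$ we wish. By (\ref{separate}), we may assume that $A(u)\cap A(v)=\{1\}$. By general position, we may also assume that $p$ embeds $\gamma$.

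Let $V$ be a regular neighborhood of $p(\gamma)$. Its preimage consists of two balls of degree two, which miss $\Lambda$, and of $d-4$ balls of degree one. The ball around $\gamma$ contains two arcs of $\Lambda$, and each of the others contains at most one. Perform the desired crossing change on $K_0$ inside $V$. Each string is still unknotted, so the covering of $\Bd V$ again extends to a covering of $V$ by balls. The covering manifold is therefore still $S^3$, and the only effect on the link type of $\Lambda$ is the crossing change along $\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{transfer}]
Identify $L_0$ with $\Lambda$, by Lemma \ref{embed}. We use constraints $(u,v)$ of two types. In the first type $A(u)\cap A(v)=\emptyset$. In the second type $A(u)\cap A(v)=\{1\}$, and the lifts of $u$ and $v$ at sheet $1$ are meridians of $\Lambda$ which represent a pair of $\C$ in $\pi_1(S^3-\Lambda)$.

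Let $q:M\to S^3$ be admissible over $\Lambda$. Then $p\circ q$ is locally simple, and the support of each meridian $u$ lies over $A(u)$. So $p\circ q$ satisfies every constraint of either type.

For the converse, we put in $\C'$ one constraint of the second type for each pair of $\C$, as we can by (\ref{separate}). We add finitely many constraints of the first type, which are chosen in the four steps below and do not depend on the covering. Consider an admissible covering over $K_0$, with set of sheets $\Omega$. We may assume that its degree exceeds one, since $S^3$ is always an admissible covering of degree one.

Call a meridian $w$ a {\sl flag} if $\omega(w)$ moves $1$. Fix two flags $f_1,f_2$ with $A(f_1)\cap A(f_2)=\{1\}$, and put
$$\Omega_1=\supp f_1\cap\supp f_2 .$$

\smallskip\noindent{\bf Step 1.} {\sl If $A(u)\cap A(v)=\{1\}$, then four constraints of the first type force $\supp u\cap\supp v\subset\Omega_1$.}

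Let $w$ be a flag such that $A(w)$ meets $A(u)\cup A(v)$ only in $1$. Then $(u,v^w)$ is of the first type, and by (\ref{force}) it forces
\begin{equation}\label{flag}
\supp u\cap\supp v\subset\supp w .
\end{equation}
Since $d=1+6(r+1)$, there are flags $w_1,w_2$ whose sets $A(w_i)$ meet each other, and $A(u)\cup A(v)\cup A(f_1)\cup A(f_2)$, only in $1$. Four applications of (\ref{flag}) give $\supp u\cap\supp v\subset\supp w_1\cap\supp w_2\subset\Omega_1$.

\smallskip\noindent{\bf Step 2.} {\sl We can force $\Omega_1$ to be $H$-invariant and non-empty.}

For the invariance, apply Step 1 to $(f_1^h,f_2^h)$, where $h$ runs over a finite generating set of $H$.

Now fix a meridian $\mu$. For each $j\in A(\mu)$ choose a meridian $w_j$ with $A(w_j)\cap A(\mu)=\{j\}$ and $\omega(w_j)=(j\ j')$, where the sheets $j'$ are distinct. Let $g$ be the product of the $w_j$. Then $(\mu,\mu^g)$ is of the first type, and we impose it. Since $\supp\mu$ is non-empty, (\ref{force}) shows that it meets some $\supp w_j$. For each $j$, conjugate the pair $(\mu,w_j)$ by an element whose monodromy sends $j$ to $1$, and apply Step 1. This forces $\Omega_1\ne\emptyset$.

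\smallskip\noindent{\bf Step 3.} {\sl We can force every meridian $v$ with $1\notin A(v)$ to fix $\Omega_1$ pointwise.}

Since $H$ has finite index, these meridians form finitely many classes under conjugation by $H$. By Step 2 it suffices to treat one $v$ in each class. Choose a flag $w$ such that $A(w)$ misses $A(v)$ and meets $A(f_1)\cup A(f_2)$ only in $1$. Force $\Omega_1\subset\supp w$ by (\ref{flag}), and impose $w\perp v$.

\smallskip\noindent{\bf Step 4.} {\sl The covering factors through $p$.}

If $g\notin H$, then $A(f_1^g)\cap A(f_2^g)$ does not contain $1$. By Step 3, one of the $f_i^g$ fixes $\Omega_1$ pointwise, while it moves every point of $g\Omega_1$. Hence $g\Omega_1\cap\Omega_1=\emptyset$. By transitivity, the translates of $\Omega_1$ form a partition of $\Omega$ indexed by $G/H$. So the covering is $p\circ q$, where $q$ is the covering over $p^{-1}(K_0)$ given by the action of $H$ on $\Omega_1$.

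\smallskip
Local degrees multiply. So $q$ is locally simple, and is unbranched over the singular component of $p$. By Step 3 it is unbranched over the pseudo-singular components outside $\Lambda$. Thus $q$ is a covering over $\Lambda$, and the constraints of the second type show that it is admissible for $\C$.
\end{proof}

\begin{remark}\label{effective}
The constructions in Propositions \ref{realize} and \ref{transfer} are algorithmic. The data of Lemma \ref{embed} can be found by enumerating labelled knot diagrams, choices of $\Lambda$, and simplicial isomorphisms between subdivisions of the resulting pairs and of $(S^3,L_0)$. The lemma guarantees that this search ends. The remaining steps are computations with words and permutations, and insertions of a fixed tangle along explicit arcs.
\end{remark}

\section{Proof of Theorem \ref{main}}\label{proof1}

\paragraph{The grid link.}
Choose two interior points $p_1,p_2\in B^2$, and consider
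$$Q=(\{p_1,p_2\}\times S^1)\cup(S^1\times\{p_1,p_2\})\subset\Bd(B^2\times B^2)=S^3 .$$
Let $x_1,x_2$ and $y_1,y_2$ be the standard meridians in the two disc factors, and put $a=x_1x_2$ and $b=y_1y_2$. By van Kampen's theorem, the group $G_Q$ of $Q$ is generated by these meridians, with relations $[x_i,b]=[y_i,a]=1$. In particular $a$ and $b$ commute.

Let $x_1$ and $x_2$ act on the first coordinate of a torus $\Z_{n_1}\times\Z_{n_2}$ by $t\mapsto1-t$ and $t\mapsto-t$, and let $y_1$ and $y_2$ act in the same way on the second. Then $a$ and $b$ are the unit translations. Each pair of reflections defines a branched covering of the disc by a disc, and the covering over $Q$ is the boundary of their product. So its total space is $S^3$.

\paragraph{Encoding a tile set.}
Let $\W=\{1,\dots,N\}$. Let $L_\W$ be the split union of $Q$ and of $2N$ unknots, with meridians $t_1,\dots,t_N,t'_1,\dots,t'_N$. Put $g=t_1\cdots t_N$ and $g'=t'_1\cdots t'_N$. We impose the following constraints:
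\begin{enumerate}
\item[(C1)] $z\perp z^g$ and $z\perp z^{g'}$, for $z\in\{x_1,x_2,y_1,y_2\}$;
\item[(C2)] $t_i\perp t'_j$, for $i\ne j$;
\item[(C3)] $t_i^a\perp t'_j$ if $j$ may not be placed to the right of $i$, and $t_i^b\perp t'_j$ if $j$ may not be placed above $i$.
\end{enumerate}

\begin{lemma}\label{decode}
Consider a finite action which satisfies {\rm(C1)--(C3)}, and let $X$ be the set of sheets moved by $G_Q$. Each $s\in X$ is moved by exactly one $t_i$ and by exactly one $t'_j$, and $i=j$. The map $\theta(s)=i$ is a tiling of $X$.
\end{lemma}

\begin{proof}
By (C1) and (\ref{force}), $s$ is moved by $g$ and by $g'$, hence by some $t_i$ and some $t'_j$. By (C2), any such indices are equal. The set $X$ is invariant under $a$ and $b$. If $\theta(s)=i$ and $\theta(as)=j$, then $as\in\supp t_i^a\cap\supp t'_j$. So $j$ may be placed to the right of $i$, by (C3). The argument for $b$ is the same.
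\end{proof}

Conversely, let $\theta$ be a tiling of a disjoint union of tori $X$. We define its {\sl standard action} on $X\times\{0,1,2\}$, calling $X\times\{l\}$ the {\sl layer} $l$. The group $G_Q$ acts as above on layer $0$, and trivially elsewhere. For each $s$ with $\theta(s)=i$, the meridian $t_i$ exchanges $(s,0)$ with $(s,1)$, and $t'_i$ exchanges $(s,0)$ with $(s,2)$. These meridians fix all other sheets. Then $g$ and $g'$ send layer $0$ to layers $1$ and $2$, so (C1) holds. Two supports appearing in (C2) or (C3) could only meet in layer $0$, where they are disjoint because $\theta$ is a tiling.

\paragraph{The knot.}
We may assume that no tile can be placed to the right of itself. Indeed, we can replace $\W$ by $\W\times\Z_2$ and require the second coordinate to alternate along rows. This does not affect the existence of periodic tilings.

Fix a 2-universal knot $U$ \cite{HLM04}, with meridian $\mu$, and let $L_0$ be the split union of $L_\W$ and $U$. Let $\C$ consist of (C1)--(C3) and
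\begin{enumerate}
\item[(C4)] $\mu\perp\mu^a$;
\item[(C5)] $t_i\perp t_i^{\,h}$ and $t'_i\perp (t'_i)^{h'}$ for all $i$, where $h=a\,a^g$ and $h'=a\,a^{g'}$.
\end{enumerate}
Apply Proposition \ref{transfer} to $(L_0,\C)$, and then Proposition \ref{realize} with $k=\kappa(M)$. This produces a knot $K$, algorithmically by Remark \ref{effective}.

\paragraph{Proof of (i).}
Suppose that $\W$ tiles a torus $R=\Z_{n_1}\times\Z_{n_2}$. Our assumption on $\W$ gives $n_1\geq2$. Let $M'$ be any closed 3-manifold, and let $O$ be the set of sheets of a locally simple covering $M'\to S^3$ over $U$. Take the standard action for $X=O\times R$, with every copy of $R$ tiled in the same way. Let the group of $U$ act on the subset $O\times\{(0,0)\}$ of layer $0$ as it does on $O$, and trivially elsewhere.

The translation $a$ moves this subset off itself, so (C4) holds. The element $h$ translates layers $0$ and $1$ one step to the right, and $h'$ does the same to layers $0$ and $2$. Since horizontally adjacent tiles differ, (C5) holds.

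The graph of orbits is a tree: one torus is attached at each point of $O$, and two orbits of size two are attached at each point of each torus. The orbit $O$ gives $M'$, and every other orbit gives $S^3$. So $M'$ is an admissible covering over $L_0$. By Propositions \ref{transfer} and \ref{realize}(i), it is a locally simple covering over $K$. The degree of this covering is a multiple of $d$, so its branching set is exactly $K$.

\paragraph{Proof of (ii).}
Suppose that $\W$ has no periodic tiling, and consider an admissible covering over $L_0$. The set $X$ of Lemma \ref{decode} must be empty. So $G_Q$ acts trivially, and hence so do $a$, $h$ and $h'$. Now (C4) and (C5) say that $\mu$, $t_i$ and $t'_i$ have empty supports. Thus the covering has degree one.

If $M$ were a locally simple covering over $K$, it would be an admissible covering over $L_0$, by Propositions \ref{realize}(ii) and \ref{transfer}. This is impossible, since $M\ne S^3$. \qed

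\section{Proof of Theorem \ref{single}}\label{proof2}

We now fix the tile set, and let the summands of the covering manifold count certain tiles. The first lemma uses the usual simulation of Turing machines by tilings, for which see \cite{R71}.

\begin{lemma}\label{machine}
There are a non-recursive set $D$ of natural numbers, a tile set $\W$, and disjoint subsets $I_1,I_2\subset\W$ with the following properties.
\begin{enumerate}
\item[(i)] If $n\in D$, then some torus with at least three rows has a tiling with exactly one point tiled by $I_1$ and exactly $n$ points tiled by $I_2$, all in the same row.
\item[(ii)] If a tiling of a finite set has exactly one point tiled by $I_1$ and exactly $n$ points tiled by $I_2$, then $n\in D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be recursively enumerable and not recursive. Take a deterministic Turing machine with a one-sided tape, which starts on a blank first cell followed by $n$ symbols $1$, and halts if and only if $n\in D$. We assume that it erases the tape before halting, and then repeats its last configuration forever.

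Fill each cell of $\Z^2$ with a separator $\#$, or with a tape symbol and possibly a head in some state. Some cells are also declared {\sl initial}. We impose these local rules.
\begin{itemize}
\item Separators fill whole columns, and initial cells fill whole rows.
\item In an initial row, each separator is followed by a head in the starting state on a blank, and there are no other heads. All other cells contain a blank or a $1$, and each $1$ follows a head or a $1$.
\item Each non-initial row is obtained from the row below by the transition rules. Heads do not collide or move onto separators.
\item In the row below an initial row, all tape symbols are blank and all heads have halted.
\end{itemize}
Let $\W$ be the set of legal $3\times3$ patterns, with adjacency defined by overlapping. Let $I_1$ and $I_2$ consist of the patterns whose central cell is an initial separator and an initial $1$, respectively. A halting computation, padded with blank columns and repeated rows, fills a torus as in (i).

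For (ii), each orbit of the finite set gives a doubly periodic filling of $\Z^2$. If there is no initial row, no tile of $I_1\cup I_2$ occurs. If there are initial rows but no separators, then there are no heads. So the content of an initial row persists until the next one, and must be blank. Again no tile of $I_1\cup I_2$ occurs. In the remaining case the plane is cut into finite rectangles, each showing a halting computation. Hence every point tiled by $I_2$ belongs to the input that follows a point tiled by $I_1$. The length of this input is in $D$, and its cells are distinct points of the finite set, having distinct distances from the preceding separator.
\end{proof}

Put $U_1=K(7,11)$ and $U_2=K(7,13)$. Their double branched coverings are $P_1=\Sigma(2,7,11)$ and $P_2=\Sigma(2,7,13)$.

\begin{lemma}\label{double}
Let $Z$ be a homology sphere which is a covering over $U_l$, with local degree two at every point over the knot. Then the covering has degree two.
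\end{lemma}

\begin{proof}
Write $U_l=K(7,s)$. Over the knot and the two exceptional fibers, (\ref{mult}) gives $\alpha j=2$, $7$ and $s$, respectively. These numbers are prime and the multiplicities are coprime, so in each case at most one fiber has $j=1$. The Riemann--Hurwitz formula gives
$$2m-2\geq(m-1)\Bigl(\frac12+\frac67+\frac{s-1}s\Bigr),$$
which forces $m=1$. Then $\Pi=14s$, and $f=2$ by (\ref{link}).
\end{proof}

\paragraph{The knot.}
Take $\W$ from Lemma \ref{machine}, and let $L_0$ be the split union of $L_\W$, $U_1$ and $U_2$. Let $F_l$ be a finite set of meridians which generates the group of $U_l$. We impose (C1)--(C3) and, for $l=1,2$ and all $z,z'\in F_l$, the constraints
\begin{enumerate}
\item[(D1)] $t_i\perp z$, for $i\notin I_l$;
\item[(D2)] $t_i\perp(t'_j)^{w}$, for $i,j\in I_l$, where $w=zz'z^{-1}$;
\item[(D3)] $z\perp z^{v}$, where $v=b\,b^z$.
\end{enumerate}
Let $K$ be the knot obtained from Propositions \ref{transfer} and \ref{realize}, with $k=0$. Let $M_n$ be the connected sum of $P_1$ with $n$ copies of $P_2$, all oriented as double coverings of $S^3$. Since $\kappa(M_n)=0$, this manifold is a locally simple covering over $K$ if and only if it is an admissible covering over $L_0$. We prove that this happens if and only if $n\in D$.

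\paragraph{`If'.}
Take the standard action of the tiling in Lemma \ref{machine}(i). For each $s$ with $\theta(s)\in I_l$, add a sheet $(s,3)$, and let every $z\in F_l$ exchange it with $(s,0)$. Then (D1) is clear. In (D2) the first support lies in layers $0$ and $1$, and the second in layers $2$ and $3$. The element $v$ of (D3) sends $(s,0)$ to $(bs,0)$ and $(s,3)$ to $(b^2s,0)$. These lie outside $\supp z$, because the torus has at least three rows. So the covering is admissible. Its graph of orbits is a tree, and the new orbits give the summands of $M_n$.

\paragraph{`Only if'.}
Let $M_n$ be an admissible covering. Take the tiling $\theta$ of $X$ given by Lemma \ref{decode}, and put $X_l=\theta^{-1}(I_l)$. Let $z,z'\in F_l$.

By (D3) and (\ref{force}), each $s\in\supp z$ is moved by $b$ or by $b^z$. So $s$ or $zs$ belongs to $X$, and hence to $X_l$ by (D1). This gives $\supp z\subset X_l\cup zX_l$. By (D2) with $i=j$ and (\ref{force}), we have $zX_l\subset\supp z'$, and the case $z=z'$ gives $X_l\subset\supp z'$ as well. Finally, (D2) with $z=z'$ gives $X_l\cap zX_l=\emptyset$. So all the elements of $F_l$ have the same support, and it has $2|X_l|$ points.

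It follows that the meridians of $U_l$ have no fixed points on any non-trivial orbit of its group. The covering given by such an orbit is a summand of $M_n$, hence a homology sphere. By Lemma \ref{double}, the orbit has size two and the covering is $P_l$. So there are exactly $|X_l|$ such orbits.

The orbits of the unknots give $S^3$. In the quotient of $G_Q$ by the squares of the meridians, the abelian subgroup $\langle a,b\rangle$ is normal with dihedral quotient. So the orbits of $G_Q$ give manifolds with solvable fundamental group, which have no summand $P_l$. By the uniqueness of prime decomposition, $|X_1|=1$ and $|X_2|=n$. Then $n\in D$ by Lemma \ref{machine}(ii). \qed

\section{Final remarks and open questions}

\begin{remark}
For links, the case $M=S^3$ is undecidable too. Apply Proposition \ref{realize}, with $k=0$, directly to the pair $(L_0,\C)$ of Section \ref{proof1}. If $\W$ tiles periodically, then $S^3$ is a locally simple covering of degree greater than one over the resulting link $L$. Otherwise, no simply connected manifold is such a covering. Here the branching set may be a proper sublink of $L$. In algebraic terms, consider the quotient of a link group by the squares of the meridians. No algorithm decides whether it has a proper subgroup of finite index generated by meridians.
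\end{remark}

\begin{remark}
For simple coverings the existence problem is decidable. If a knot group is generated by $n$ meridians, a connected simple covering has degree at most $n+1$, and one can argue as in the proof of Corollary \ref{degree}.
\end{remark}

Lemma \ref{pretzel} depends on the meridians being involutions, since this is what makes $\langle c\rangle$ a normal subgroup. We do not know a substitute for it when the local degrees are arbitrary.

\begin{question}
Is there an algorithm which decides whether a knot is universal?
\end{question}

The tangle $T$ is built by a satellite operation, which suggests a second question.

\begin{question}
Is 2-universality undecidable for hyperbolic knots? Can the knot of Theorem \ref{single} be chosen hyperbolic?
\end{question}

\end{document}
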